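\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pw}{\mathbf{P}}
\newcommand{\tP}{\widetilde{\mathbb{P}}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\Map}{\mathfrak{M}_\infty}
\newcommand{\Half}{\mathfrak{H}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\dgr}{d_{\mathrm{gr}}}
\newcommand{\Disp}{\mathcal{D}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Surf}{\mathcal{S}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\Reff}{\mathcal{R}_{\mathrm{eff}}}
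\newcommand{\rootface}{f_{\mathrm{r}}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}

\title{Infinite stable Boltzmann planar maps:\\ beyond the subdiffusivity exponent $1/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that in $n$ steps the simple random walk on an infinite stable Boltzmann map of type $a\in(3/2,5/2]$ travels a distance at most of order $(n\log n)^{1/(2a-1)}$. When the face degrees have all their moments we prove a matching lower bound, so that the displacement exponent equals $1/4$. This covers the Uniform Infinite Planar Quadrangulation, for which the value $1/4$ was conjectured by Benjamini and Curien. In the dense phase $a<2$ we show that the exponent is strictly smaller than $1/3$. The proofs combine the peeling process with circle packings and with Brownian motion on the Riemann surface of the map.
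\end{abstract}

\section{Introduction}

How far does a simple random walk go in $n$ steps on a random planar map? For the Uniform Infinite Planar Quadrangulation (UIPQ), Benjamini \& Curien~\cite{BC} conjectured that the answer is about $n^{1/4}$ and proved the upper bound $n^{1/3+o(1)}$. Curien \& Marzouk~\cite{CM} later obtained the bound $1/3$ on the exponent for the whole family of stable Boltzmann maps, which may have large faces. We prove the conjecture for all critical bipartite Boltzmann maps with light-tailed face degrees. We also lower the bound $1/3$ in the rest of the family, except at one value of the parameter.

\paragraph{Infinite discrete stable maps.}
Our setting is that of~\cite{CM}. Maps are planar, bipartite, and rooted at an oriented edge, with origin $\rho$ and with the face $\rootface$ on its right. A sequence $\q=(q_k)_{k\ge1}$ of non-negative numbers gives to each finite map the weight $\prod_f q_{\deg(f)/2}$. When $\q$ is admissible and critical, the corresponding random map conditioned to be large converges locally to an infinite one-ended map $\Map$, see~\cite{BjS,Ste,Cur}. The sequence $\q$ has \emph{type} $a\in(3/2,5/2)$ if $\P(\deg(\rootface)\ge n)\sim Cn^{3/2-a}$ in $\Map$, and type $a=5/2$ if $\deg(\rootface)$ has a finite mean. The UIPQ is of type $5/2$. Balls of radius $R$ in $\Map$ have about $R^{2a-1}$ vertices.

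Let $(X_k)_{k\ge0}$ be the simple random walk on $\Map$ started from $\rho$, and put
\[\Disp_n=\max_{0\le k\le n}\dgr(X_0,X_k),\]
where $\dgr$ is the graph distance. The probability $\P$ averages over both the map and the walk. We write $Y_n\lesssim Z_n$ if $\lim_{C\to\infty}\limsup_n\P(Y_n>CZ_n)=0$, and $Y_n\approx Z_n$ if moreover $Z_n\lesssim Y_n$. ``With high probability'' means with probability tending to $1$. The main theorem of~\cite{CM} states that $\Disp_n/(n^{1/3}\log n)\to0$ in probability for every $a$. Our first result bounds the exponent by the inverse of the volume growth exponent.

\begin{thm}\label{thm:upper}
For every critical weight sequence of type $a\in(\frac32,\frac52]$,
\[\Disp_n\lesssim (n\log n)^{\frac1{2a-1}}.\]
\end{thm}

This exponent is below $1/3$ throughout the dilute phase $a>2$. At $a=5/2$ it equals $1/4$, and it is then optimal under a moment assumption.

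\begin{thm}\label{thm:quarter}
Let $\q$ be a critical weight sequence such that $\deg(\rootface)$ has finite moments of all orders. Then
\[\frac{\log \Disp_n}{\log n}\xrightarrow[n\to\infty]{(\P)}\frac14 .\]
If $\deg(\rootface)$ has an exponential moment, as in the UIPQ, then there exists $C>0$ such that, with high probability, $n^{1/4}\log^{-C}n\le\Disp_n\le n^{1/4}\log^{C}n$.
\end{thm}

In the dense phase $a<2$, a different argument also goes below $1/3$.

\begin{thm}\label{thm:dense}
For every critical weight sequence of type $a\in(\frac32,2)$, there exists $s<1/3$ such that $\Disp_n/n^{s}\to0$ in probability.
\end{thm}

\begin{rem}\label{rem:spectral}
Under the assumption of Theorem~\ref{thm:quarter}, we also show that the effective resistance from $\rho$ to distance $R$ is $R^{o(1)}$, and that the return probability at time $2n$, given the map, is $n^{-1+o(1)}$. Both statements hold in probability, with polylogarithmic errors when $\deg(\rootface)$ has an exponential moment. In this sense the UIPQ has spectral dimension $2$.
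\end{rem}

\paragraph{Known results.}
Counting the pioneer points of the walk gives the exponent $1/3$ for the UIPQ~\cite{BC} and $1/(2a-2)$ in the dilute phase~\cite{CMround}; see Lee~\cite{Lee1} for a general bound of the same form. For bounded face degrees, the value $1/3$ was slightly lowered in~\cite{CMfast}. Apart from this, the best bound for $\Map$ that we know of is that of~\cite{CM}.

The exponent $1/4$ is known for the type II uniform infinite \emph{triangulation}, by the works of Gwynne \& Miller~\cite{GM} and Gwynne \& Hutchcroft~\cite{GH}. They rely on a mating-of-trees coupling with Liouville quantum gravity, which is not available for general Boltzmann maps. Lee~\cite{Lee2} proved general relations between the volume, resistance and displacement exponents, and recorded that the last two were open for the UIPQ. Budzinski \& Leh\'ericy~\cite{BL} obtained lower bounds on resistances in uniform half-plane maps from self-duality.

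Several recent preprints deal with decorated maps. Holden~\cite{Hol} proves an invariance principle on tree-weighted maps. The preprints~\cite{OAI} announce the convergence of the conformal structure of Fortuin--Kasteleyn maps, a family which includes uniform maps, and the convergence of the walk in the FK--Ising and tree-weighted cases. We use none of these results, nor any input from Liouville quantum gravity.

\paragraph{What remains open about the exponent?}
One would like to know the exponent for every $a$. We determine it only at $a=5/2$, and our lower bound there needs the moment assumption. For $a<5/2$ we do not prove that the exponent exists, and we do not expect our upper bounds to be sharp. At $a=2$, Theorem~\ref{thm:upper} improves only the logarithmic factor of~\cite{CM}.

\paragraph{Organisation.}
Section~\ref{sec:strategy} contains two general tools and an outline of the arguments. Section~\ref{sec:peeling} collects what we need about the peeling process. Theorems~\ref{thm:upper}, \ref{thm:quarter} and~\ref{thm:dense} are proved in Sections~\ref{sec:upper}, \ref{sec:lower} and~\ref{sec:dense} respectively. The constants $c,C>0$ may change from line to line.

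\section{Strategy of the proofs}\label{sec:strategy}

\subsection{Subdiffusivity from functions of small energy}

On a fixed graph, $\Pw_v$ is the law of the walk started from $v$ and $B_R(v)$ is the set of vertices within distance $R$ of $v$. We put $B_R=B_R(\rho)$. For a real function $g$ on the vertices and a set of vertices $H$, let $\En_H(g)$ be the sum of $(g(u)-g(v))^2$ over the edges $uv$ with both ends in $H$. We drop the index when $H$ contains every vertex. The next lemma is an elementary form of the Markov type inequality~\cite{NPSS}, which was applied to random maps in~\cite{Lee1,GH,Lee2}.

\begin{lem}\label{lem:energy}
On any locally finite graph, for all $H$, $g$, $\lambda>0$ and $n\ge1$,
\[\sum_v\Pw_v\Big(X_0,\dots,X_n\in H\text{ and }\max_{k\le n}|g(X_k)-g(X_0)|\ge\lambda\Big)\le\frac{8n}{\lambda^2}\,\En_H(g).\]
\end{lem}

\begin{proof}
It suffices to bound finite partial sums, so we may assume that the graph is finite. Consider the chain on $H$ which moves like the walk but stays put instead of leaving $H$. It is reversible with respect to the measure $\deg(\cdot)\ge1$, and it agrees with the walk on the event of the statement.

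For $j\in\mathbb Z$, let $A_j=H\cap\{g\le j\lambda/2\}$ and $A_j'=H\cap\{g\ge(j+1)\lambda/2\}$. On our event the chain visits both $A_j$ and $A'_j$ for some $j$. So at some time $k<n$ it is in one of these two sets, and it then reaches the other before returning to the first. Start the chain from the measure $\deg(\cdot)$. For given $j$ and $k$, the last event has mass at most twice the effective conductance between $A_j$ and $A_j'$ in the subgraph induced by $H$. By the Dirichlet principle, this conductance is at most $4\lambda^{-2}\En_H(g_j)$, where $g_j$ is $g$ truncated at the levels $j\lambda/2$ and $(j+1)\lambda/2$. Finally $\sum_j\En_H(g_j)\le\En_H(g)$.
\end{proof}

The lemma averages over the starting point, and we return to the root by stationarity. The map $\Map$ is a local limit of finite maps whose root edge is uniformly distributed. Hence the map seen from $X_k$ has the same law for all $k$. Moreover the finite measure $\tP=\deg(\rho)^{-1}\cdot\P$ satisfies the mass transport principle~\cite{BS,AL}:
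\begin{equation}\label{eq:mtp}
\tE\sum_v\phi(\rho,v)=\tE\sum_v\phi(v,\rho)
\end{equation}
for every non-negative function $\phi$ of the unrooted map and of two of its vertices. The degree of the origin has an exponential tail~\cite{BjS,Cur}:
\begin{equation}\label{eq:deg}
\P(\deg(\rho)\ge k)\le Ce^{-ck}.
\end{equation}
Since $\P(E)\le k\,\tP(E)+\P(\deg(\rho)>k)$, events of small $\tP$-measure have small probability.

\subsection{Outline}

When the walk has reached distance $R$, its trace has disconnected about $R^{2a-1}$ vertices from infinity, and most pairs of them from each other. On the other hand, a connected set which separates three given points is macroscopic in a suitable circle packing. By Lemma~\ref{lem:energy} the walk is slow to produce such sets, and Theorem~\ref{thm:upper} follows. The use of conformal weights to bound the speed of the walk comes from~\cite{Lee1,GH}, following~\cite{BS}.

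For Theorem~\ref{thm:quarter} we need an upper bound on resistances. This amounts to showing that $B_R$ spans few Euclidean scales once the map is uniformised. We peel the map along a Brownian motion, as suggested in~\cite[Section~5.1]{BC}; the Riemann surface of a map was studied by Gill \& Rohde~\cite{GR}. At each Euclidean scale, the Brownian motion has a fair chance of forcing a large relative change of the perimeter of the explored region. But the law of the perimeter does not depend on the exploration, and it allows few such changes. Counting the same events in these two ways is in the spirit of Curien's conditional results on $\mathrm{SLE}_6$ explorations~\cite{Cglimpse}.

In the dense phase, the argument of~\cite{CM} rests on the $R^{4-2a}$ cut edges which separate the origin from infinity. To prove Theorem~\ref{thm:dense} we add the resistance of the pieces lying between these edges. These pieces contain smaller chains of the same kind, which leads to a self-improving inequality.

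\section{Peeling of \texorpdfstring{$\Map$}{the map}}\label{sec:peeling}

\subsection{Filled-in peeling}

We recall Budd's peeling process~\cite{Budd}; see~\cite{Cur} for a full account. We double the root edge so as to create a face $f_0$ of degree $2$. The walk ignores the extra edge.

An exploration is a decreasing sequence $(\uu_k)_{k\ge0}$ of infinite connected subgraphs, the \emph{unexplored parts}, where $\uu_0$ is the whole map. Let $\Omega_k$ be the face of $\uu_k$ containing $f_0$. It is an open topological disc, whose \emph{contour} is a cyclic sequence of $2P_k$ \emph{sides} of edges. The \emph{explored part} $\ee_k$ consists of the original faces contained in $\Omega_k$, glued along the edges which are not in $\uu_k$. At each step an algorithm selects a side of the contour, using only $\ee_k$ and independent randomness, and the corresponding edge is deleted (\emph{peeled}). If $P_k=p$, the possible outcomes are as follows.
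\begin{itemize}
\item A new face of degree $2j$ is \emph{discovered} behind the edge and merges with $\Omega_k$. Then $P_{k+1}=p+j-1$. This has probability $\nu(j-1)\,h(p+j-1)/h(p)$.
\item The edge is a bridge of $\uu_k$, and its deletion detaches a finite component which carries $2j\ge0$ sides of the contour. This component is \emph{swallowed}, that is, removed from the unexplored part. Then $P_{k+1}=p-j-1$. This has probability $\frac12\nu(-j-1)\,h(p-j-1)/h(p)$ for each of the two possible positions, left or right, of the component. The component is an independent finite Boltzmann map of perimeter $2j$.
\end{itemize}
Given $\ee_k$, the law of $\uu_k$ depends only on $P_k$. Here $\nu$ is a probability measure on $\mathbb Z$ determined by $\q$, and for $a<5/2$ there are $c_\pm>0$ such that
\begin{equation}\label{eq:tails}
\nu(-j)\sim c_-j^{-a}\qquad\text{and}\qquad\nu([j,\infty))\sim c_+j^{1-a}.
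\end{equation}
The function $h$ is given by $h(p)=2p\,4^{-p}\binom{2p}{p}$ for $p\ge1$ and vanishes for $p\le0$. Since $h(1)=1$ and $h(p+1)/h(p)=1+\frac1{2p}$, we have
\begin{equation}\label{eq:h}
\sqrt{p'/p}\le h(p')/h(p)\le p'/p\qquad\text{for }1\le p\le p'.
\end{equation}

\subsection{Geometric estimates}

Our main input is the following combination of Theorem~1 and Propositions~1 and~2 of~\cite{CMround}. Let $V_k$ be the number of vertices swallowed during the first $k$ steps.

\begin{prop}[\cite{CMround}]\label{prop:round}
Let $\q$ be critical of type $a\in(\frac32,\frac52]$, fix any peeling algorithm, and put $R_k=k^{1/(2a-2)}$.
\begin{enumerate}[label=(\roman*)]
\item We have $P_k\approx R_k^2$ and $V_k\approx R_k^{2a-1}$.
\item We have $|B_R|\approx R^{2a-1}$. The largest distance from $\rho$ to a vertex that $B_R$ separates from infinity is $\lesssim R$.
\item For every $\varepsilon>0$ there exist $c,C>0$ such that for large $k$, with probability at least $1-\varepsilon$, all the faces incident to $B_{cR_k}$ belong to $\ee_k$ and all the vertices of $\ee_k$ belong to $B_{CR_k}$.
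\end{enumerate}
\end{prop}

Call a vertex \emph{$\Delta$-heavy} if it has degree larger than $\Delta$ or is incident to a face of degree larger than $\Delta$.

\begin{lem}\label{lem:heavy}
If $\deg(\rootface)$ has all its moments then, for every $\delta>0$, with high probability $B_R$ contains no $R^\delta$-heavy vertex. If $\deg(\rootface)$ has an exponential moment, the same holds with $C\log R$ in place of $R^\delta$, for some $C$.
\end{lem}

\begin{proof}
The root edge is uniform among the edges leaving $\rho$, so
\[\tP(\rho\text{ is $\Delta$-heavy})\le\P(\deg(\rho)>\Delta)+\P(\deg(\rootface)>\Delta).\]
Let $\phi(u,v)$ be the indicator that $v$ is $\Delta$-heavy, $u\in B_R(v)$ and $|B_R(v)|\le R^5$. By~\eqref{eq:mtp}, the event that $|B_{2R}|\le R^5$ and $B_R$ contains a $\Delta$-heavy vertex has $\tP$-measure at most $R^5\,\tP(\rho\text{ is $\Delta$-heavy})$. We conclude with~\eqref{eq:deg} and Proposition~\ref{prop:round}(ii).
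\end{proof}

\subsection{Oscillations of the perimeter}

Call an interval of times a \emph{$\theta$-oscillation} if $\max P\ge(1+\theta)\min P$ on this interval.

\begin{lem}\label{lem:osc}
Fix any algorithm and any sequence $\theta=\theta(k)\in(0,1]$. With high probability as $k\to\infty$, the interval $[0,k]$ contains fewer than $\theta^{-2}\log^2k$ $\theta$-oscillations with disjoint interiors.
\end{lem}

\begin{proof}
By the transition probabilities, $Y_i=1/h(P_i)$ is a positive supermartingale with $Y_0=1$. Put $T_0=0$, and let $T_{m+1}$ be the first $i>T_m$ such that $P_i/P_{T_m}\notin((1+\theta)^{-1/2},(1+\theta)^{1/2})$. These times are finite because $P$ is unbounded. If $[i,i']$ is a $\theta$-oscillation, then $(i,i']$ contains some $T_m$.

The ratio $Z=Y_{T_{m+1}}/Y_{T_m}$ has conditional mean at most $1$, and $|\sqrt Z-1|\ge c\theta$ by~\eqref{eq:h}. Since $2\sqrt Z=1+Z-(\sqrt Z-1)^2$, the conditional mean of $\sqrt Z$ is at most $1-c\theta^2$. As $\sqrt Y$ is also a supermartingale,
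\[\E\big[\sqrt{Y_k}\,\mathbf 1_{T_m\le k}\big]\le\E\big[\sqrt{Y_{T_m}}\big]\le e^{-c\theta^2m}.\]
With high probability $Y_k\ge1/P_k\ge k^{-4}$. Hence $\P(T_m\le k)\le k^2e^{-c\theta^2m}+o(1)$, which tends to $0$ for $m=\lceil\theta^{-2}\log^2k\rceil$.
\end{proof}

\section{Subdiffusivity via circle packings}\label{sec:upper}

\subsection{Separating three points}

Say that a set of vertices $T$ \emph{isolates} a pair of distinct vertices $(x,y)$ if $T$ meets every path from $x$ to $y$ and every infinite simple path started from $x$ or from $y$. Define
\[Q_{n,\Delta}(v,x,y)=\Pw_v\Big(\{X_0,\dots,X_n\}\text{ isolates }(x,y)\text{ and }\max_{k\le n}\deg(X_k)\le\Delta\Big).\]
The following estimate is deterministic and does not involve the degrees of the faces.

\begin{prop}\label{prop:three}
There is an absolute constant $C$ such that, in every infinite locally finite planar map without loops, for all $x\ne y$ and all $n,\Delta\ge1$,
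\[\sum_vQ_{n,\Delta}(v,x,y)\le C\Delta n.\]
\end{prop}

We derive it from an embedding lemma. Distances on the unit sphere $\mathbb S^2$ are those of $\mathbb R^3$.

\begin{lem}\label{lem:cells}
Let $x,y,z$ be distinct vertices of a finite planar map $\mathfrak m$ without loops. One can associate with each vertex $v$ a non-empty compact set $K_v\subset\mathbb S^2$ in such a way that:
\begin{enumerate}[label=(\roman*)]
\item $\sum_v\diam(K_v)^2\le C$, an absolute constant;
\item $K_u\cap K_v\ne\emptyset$ whenever $u$ and $v$ are adjacent;
\item for every closed spherical cap $O$, the vertices $v$ with $K_v\cap O\ne\emptyset$ induce a connected subgraph;
\item $K_x,K_y,K_z$ contain three points at mutual distances $\sqrt3$, one each.
\end{enumerate}
\end{lem}

\begin{proof}
Insert a midpoint in each edge. In each face, whose contour now reads $w_1,\dots,w_m$ with $m\ge4$, draw a cycle $c_1,\dots,c_m$ and join $c_i$ to $w_i$ and $w_{i+1}$. Then join all the $c_i$ to a new vertex, the \emph{apex} of the face. The result is a triangulation $\mathfrak t$ without loops or multiple edges.

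Project each vertex $u$ of $\mathfrak t$ which is not an apex to a vertex $\pi(u)$ of $\mathfrak m$, as follows. An original vertex is fixed, a midpoint goes to one end of its edge, and $c_i$ goes to whichever of $w_i,w_{i+1}$ is an original vertex. Then $u$ is equal or adjacent to $\pi(u)$ in $\mathfrak t$. Moreover, adjacent vertices of $\mathfrak t$ project to equal or adjacent vertices of $\mathfrak m$.

By the circle packing theorem (see~\cite{Nac}), there are closed caps $O_u$ with disjoint interiors whose tangency graph is $\mathfrak t$. Each component of the complement of their union, or \emph{interstice}, is bounded by three mutually tangent caps. Let $K_v$ be the union of the $O_u$ with $\pi(u)=v$. After a M\"obius transformation, (iv) holds. The diameter of $K_v$ is at most three times that of the largest of its caps, so (i) follows by comparing areas. The cap of the midpoint of an edge $uv$ gives (ii).

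To prove (iii), join a point of $K_u\cap O$ to a point of $K_v\cap O$ by a path inside $O$. The caps of the apices are pairwise disjoint, and the boundary circle of each of them meets $O$ in a connected set. We can therefore reroute the path along these circles, so that it stays in $O$ and avoids the interiors of the apex caps. Between two visits to non-apex caps, the new path stays in the closure of a single interstice. Hence the non-apex caps that it meets form a connected subgraph of $\mathfrak t$. The projection of this subgraph is connected, contains $u$ and $v$, and consists of vertices $w$ with $K_w\cap O\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:three}]
It suffices to sum over a finite set of starting points. Let $A$ be the $n$-neighbourhood of this set, and pick a vertex $z\notin\{x,y\}$ in an infinite component of the complement of $A$. Let $\mathfrak m$ be a finite connected submap containing $x,y,z$ and all the edges incident to $A$. The first $n$ steps of the walk are the same in $\mathfrak m$ as in the infinite map. If their trace $T$ isolates $(x,y)$, then $T$ meets every path of $\mathfrak m$ joining two of $x,y,z$.

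Take the sets $K_v$ of Lemma~\ref{lem:cells} and pick $\varphi(v)\in K_v$. We claim that $\bigcup_{v\in T}K_v$ is not contained in the open ball of radius $1/2$ around $\varphi(X_0)$. Indeed, the complement of this ball in $\mathbb S^2$ is a closed cap which contains at least two of the three points in (iv). By (iii), two of $x,y,z$ would be joined by a path avoiding $T$. Consequently, for some $k\le n$,
\[\diam(K_{X_k})\ge1/4\qquad\text{or}\qquad|\varphi(X_k)-\varphi(X_0)|\ge1/4.\]

Let $H=\{v:\deg(v)\le\Delta\}$. By (i), at most $16C$ vertices $u$ have $\diam(K_u)\ge1/4$. For $u\in H$, reversibility gives $\sum_v\Pw_v(X_k=u)\le\deg(u)\le\Delta$. So the first case contributes at most $16C\Delta(n+1)$ to the sum. In the second case, one of the three coordinates $\varphi_i$ varies by at least $1/8$ along the walk. By (i) and (ii),
\[\sum_{i=1}^3\En_H(\varphi_i)\le2\Delta\sum_v\diam(K_v)^2\le2C\Delta,\]
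and Lemma~\ref{lem:energy} concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

We peel along the walk, as in~\cite{BC,CMround}. As long as the current position of the walker belongs to the unexplored part, we peel an edge incident to it. Once this vertex has been swallowed, all its edges are known and the walker makes a step. Thus every peeled edge has an end on the trace of the walk, and the walker is always at a vertex of the explored part.

Fix $\varepsilon>0$ and $L\ge1$. Put $V=Ln\log n$, $R=V^{1/(2a-1)}$ and $k=\lceil R^{2a-2}\rceil$. By Proposition~\ref{prop:round}, there are positive constants $\eta_0<1$, $\eta$, $A$, $A'$, which depend on $\varepsilon$ but not on $L$, with the following property. For large $n$ and $k'=\lfloor\eta_0k\rfloor$, with probability at least $1-\varepsilon$,
\[V_{k'}\ge\eta V,\qquad V_k-V_{k'}\ge\eta V,\qquad \ee_k\subset B_{AR},\qquad|B_{3AR}|\le A'V.\]
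By stationarity and~\eqref{eq:deg}, if $\Delta=C_0\log n$ with $C_0$ large enough, then with high probability $\deg(X_i)\le\Delta$ for all $i\le n$. Let $E$ be the event that all these properties hold and that $\Disp_n>AR$.

On $E$ the walker leaves $\ee_k$ by time $n$, so each of the first $k$ peeled edges has an end in $\{X_0,\dots,X_n\}$. Let $x$ be swallowed during the first $k'$ steps and $y$ during the next $k-k'$ steps. These two vertices lie in distinct finite components of the map deprived of those $k$ edges. Therefore $\{X_0,\dots,X_n\}$ isolates $(x,y)$. This gives at least $\eta^2V^2$ isolated pairs in $B_{AR}$.

We now apply~\eqref{eq:mtp} to
\[\phi(v,x)=\mathbf 1_{|B_{2AR}(x)|\le A'V}\sum_{y\in B_{2AR}(x)\setminus\{x\}}Q_{n,\Delta}(v,x,y).\]
The previous paragraph shows that $\tE\sum_x\phi(\rho,x)\ge\eta^2V^2\,\tP(E)$. Proposition~\ref{prop:three} shows that $\sum_v\phi(v,\rho)\le A'V\cdot C\Delta n$. Hence
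\[\tP(E)\le\frac{CC_0A'}{\eta^2L}.\]
If $L$ is large enough then $\P(E)\le\varepsilon$, and so $\P(\Disp_n>AR)\le3\varepsilon$ for large $n$.\qed

\section{The exponent \texorpdfstring{$1/4$}{1/4} via Brownian motion}\label{sec:lower}

The goal of this section is the following bound on the effective resistance.

\begin{prop}\label{prop:resistance}
Let $\q$ be critical of type $5/2$. Let $\Delta=\Delta(R)\ge2$ be such that, with high probability, $B_{R^2}$ contains no $\Delta$-heavy vertex. Then, for an absolute constant $C$, with high probability,
\[\Reff(\rho\leftrightarrow B_R^c)\le\Delta^C\log^3R.\]
\end{prop}

Doubling the root edge changes resistances by a factor at most $2$ and degrees by at most $1$, so we may work in the map which contains $f_0$. Since $\Delta\ge2$, absolute constants can be absorbed in powers of $\Delta$.

\subsection{The Riemann surface}

Consider the barycentric subdivision of the map. Its \emph{nodes} are the vertices, the midpoints of the edges and the centres of the faces, and each of its triangles has one node of each kind. Make every triangle equilateral with unit sides. This defines a simply connected non-compact Riemann surface. By the uniformisation theorem we identify it with a domain $\Surf$, which is either $\mathbb C$ or a disc centred at $0$. We place the centre of $f_0$ at $0$ and scale so that $\max_{z\in f_0}|z|=1$. We shall not need to know which of the two cases occurs.

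In this section faces are closed unless stated otherwise, diameters refer to $\mathbb C$, and $\Disc(z,r)$ is the open disc of centre $z$ and radius $r$. A face is \emph{tame} if it and all its vertices have degree at most $\Delta$. Let $N(f)$ be the union of the open stars, in the subdivision, of the nodes lying in $f$.

\begin{lem}\label{lem:koebe}
There is an absolute constant $C_1$ such that $\Disc(z,\Delta^{-C_1}\diam f)\subset N(f)$ for every tame face $f$ and every $z\in f$. Consequently:
\begin{enumerate}[label=(\alph*)]
\item if $f\ne f_0$ is tame and $z\in f$, then $\diam f\le\Delta^{C_1}|z|$;
\item for every $r>0$, at most $\Delta^C$ tame faces of diameter larger than $r/10$ meet $\Disc(0,8r)$;
\item if $f_0$ is tame, then $\Disc(0,\Delta^{-C_1})\subset N(f_0)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w$ be a node of $f$, surrounded by $m\le2\Delta$ triangles. The points of its star at flat distance less than $4/5$ from $w$ form an embedded disc $U_w\subset N(f)$. In the flat coordinate $\zeta$, it is mapped conformally onto the unit disc by $\zeta\mapsto(5\zeta/4)^{6/m}$. A radial segment of flat length at most $3/5$ issued from $w$ is sent into the disc of radius $(3/4)^{6/m}\le1-c/\Delta$. It thus has hyperbolic length at most $C\log\Delta$ in $U_w$. By Koebe's quarter theorem, the integral of $|dz|/\dist(z,\partial N(f))$ along this segment is at most $C\log\Delta$.

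Every point of $f$ is within flat distance $3/5$ of a node of $f$, and every such node is equal or adjacent to the centre of $f$. So any two points $z,z'\in f$ are joined by a chain of at most six such segments. The function $\dist(\cdot,\partial N(f))$ is $1$-Lipschitz, whence
\[\log\Big(1+\frac{|z-z'|}{\dist(z,\partial N(f))}\Big)\le C\log\Delta.\]
This proves the first claim, and (c) follows since $\diam f_0\ge1$. The point $0$ is a node, so it lies in $N(f)$ only if $f=f_0$, which gives (a). Finally, a point lies in at most three open stars, hence in $N(f)$ for at most $3\Delta$ tame faces $f$. Comparing areas gives (b).
\end{proof}

\subsection{Peeling along Brownian motion}

Let $W$ be a planar Brownian motion started from $0$, independent of the map and killed when it leaves $\Surf$. Almost surely it visits no vertex. We run $W$ until it hits the contour of $\Omega_k$, peel the side that it hits, and continue in $\Omega_{k+1}$. The conformal structure of $\Omega_k$ is determined by $\ee_k$. By conformal invariance, the path can therefore be sampled, up to a time change, from the explored part and independent randomness. So this is a peeling algorithm in the sense of Section~\ref{sec:peeling}.

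Write $\uu(t)$, $\Omega(t)$ and $P(t)$ for the state of the exploration at Brownian time $t$. Note that $W[0,t]\subset\Omega(t)$, and that every side of the contour of $\Omega(t)$ belongs to a face met by $W[0,t]$. Let $T(r)$ be the first time at which $|W|=r$, and put $\Lambda=100\Delta^{C_1}$.

\begin{lem}\label{lem:key}
There are absolute constants $c,C_2>0$ such that the following holds with $\theta=\Delta^{-C_2}$. Fix the map and let $r\ge\Lambda$ satisfy $\overline\Disc(0,\Lambda r)\subset\Surf$. Conditionally on $W[0,T(r)]$, with probability at least $c/\log\Lambda$, either $W[0,T(\Lambda r)]$ meets a face which is not tame, or
\[\max P(t)\ge(1+\theta)\min P(t),\qquad\text{where }t\text{ ranges over }[T(r),T(\Lambda r)].\]
\end{lem}

\begin{proof}
We find an arc of the contour which has many sides but a small diameter, and then make $W$ surround it without touching it.

\emph{Step 1: a first loop.} Let $\sigma$ be the first time after $T(r)$ at which $|W|=r$ and $W[T(r),\sigma]$ contains a loop in $\{|z|>4r\}$ surrounding $0$. Consider the event that $\sigma<T(8r)$ and that $W[T(r),\sigma]$ can be cut into $M$ consecutive pieces $W_1,\dots,W_M$ of diameter at most $r/10$. By scale and rotation invariance, its conditional probability is a constant, which is positive if $M$ is a large enough absolute constant. We work on this event. We may assume that all the faces met up to time $\sigma$ are tame, since otherwise we are done.

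The graph $\uu(\sigma)$ is infinite, connected and disjoint from the loop, so it lies outside $\Disc(0,4r)$. By Lemma~\ref{lem:koebe}(a), the contour of $\Omega(\sigma)$ lies in $\Disc(0,\Lambda r/4)$.

\emph{Step 2: cutting the contour into arcs.} Call a face \emph{small} if its diameter is at most $r/10$, and call a side of the contour small if it belongs to a small face. By Lemma~\ref{lem:koebe}(b), the number $b$ of the other sides is at most $\Delta^C$. The face of a small side lies outside $\Disc(0,3r)$, so it is met by some piece $W_i$. Label the side with one such index $i$.

Let $Z_i$ be the union of $W_i$ and of the open small faces whose closures it meets. This is a path-connected subset of $\Omega(\sigma)$ of diameter at most $3r/10$. If $Z_i\cap Z_j=\emptyset$, then no four sides carry the labels $i,j,i,j$ in this cyclic order. Otherwise the disc $\Omega(\sigma)$ would contain two disjoint paths with alternating endpoints on its contour.

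Go once around the contour and group the small sides into arcs. The current arc ends when we meet a side which is not small. It also ends when we meet a side with a label $j$ such that $Z_j\cap Z_i=\emptyset$, where $i$ is the label of the first side of the arc; that side then starts the next arc. By the previous paragraph, each ordered pair $(i,j)$ causes at most one cut of the second kind. So there are at most $1+b+M^2$ arcs, and each has diameter at most $9r/10$.

Choose $C_2$ so that $\theta\le1/(2(1+b+M^2))$ always holds. If $P(\sigma)\ge b$, there are at least $P(\sigma)$ small sides, and we pick an arc $I$ with at least $2\theta P(\sigma)$ sides. It is contained in a disc of radius $r$ inside $\{3r\le|z|\le10r\}$. If $P(\sigma)<b$, we put $I=\emptyset$.

\emph{Step 3: a second loop.} Recall that $|W_\sigma|=r$. We apply the strong Markov property three times. With probability at least $c$, the path reaches the circle of radius $20r$ without touching $I$. With probability at least $c/\log\Lambda$, it then reaches the circle of radius $\Lambda r/2$ before that of radius $10r$. With probability at least $c$, it then makes a loop around $0$ without leaving $\{\Lambda r/4<|z|<\Lambda r\}$. When this loop is complete, the unexplored part lies outside $\Disc(0,\Lambda r/4)$. So all the vertices of the contour of $\Omega(\sigma)$ have been swallowed.

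If $I\ne\emptyset$, then $I$ is connected and none of its edges has been peeled, so it has been swallowed in a single step. Its sides stayed on the contour until then, so this step decreased $P$ by at least $\theta P(\sigma)$. If $I=\emptyset$, any swallowing step decreases $P$ by at least $1\ge\theta P(\sigma)$. In both cases $\max P-\min P\ge\theta P(\sigma)\ge\theta\min P$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:resistance}]
Let $k=\lceil R^3\log R\rceil$. By Proposition~\ref{prop:round}(iii), with high probability all the faces incident to $B_R$ belong to $\ee_k$, and $\ee_k\subset B_{R^2}$. In particular all the faces of $\ee_k$ are tame with high probability. Put
\[J=\lceil\theta^{-2}\log\Lambda\,\log^3k\rceil.\]

We claim that with high probability $W$ stays in $\overline\Disc(0,\Lambda^{J+1})$ until the $k$-th peeling step. This is trivial if that closed disc is not contained in $\Surf$. Otherwise, the number of $j\in\{1,\dots,J\}$ for which the event of Lemma~\ref{lem:key} occurs with $r=\Lambda^j$ dominates a binomial variable with parameters $J$ and $c/\log\Lambda$. So it exceeds $\theta^{-2}\log^2k$ with high probability. If $T(\Lambda^{J+1})$ came before the $k$-th step, then $W[0,T(\Lambda^{J+1})]$ would meet only tame faces, and each of these events would give a $\theta$-oscillation in $[0,k]$. Lemma~\ref{lem:osc} rules this out, which proves the claim.

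By Lemma~\ref{lem:koebe}(a), the contour of $\Omega_k$ then lies in $\Disc(0,\Lambda^{J+2})$. So does $\Omega_k$, and hence every face incident to $B_R$.

Now let $g$ be a function on the vertices with $g(\rho)=1$ and $g=0$ outside $B_R$. Give to the midpoint of each edge and to the centre of each face the mean of $g$ over its vertices. Let $\tilde g$ be the extension which is affine on each equilateral triangle. It is supported by the faces incident to $B_R$. Such a face has at most $2\Delta$ triangles. By the Cauchy--Schwarz inequality, the squared oscillation of $g$ on it is at most $\Delta$ times the energy of $g$ on its edges. The Dirichlet integral is conformally invariant, so
\[\int_{\mathbb C}|\nabla\tilde g|^2\le C\Delta^2\En(g).\]
Suppose that $\En(g)\le1/(4\Delta)$. Then $g\ge1/2$ on $B_\Delta$, which contains the vertices of all the faces touching $f_0$. By Lemma~\ref{lem:koebe}(c), $\tilde g\ge1/2$ on $\Disc(0,\Delta^{-C_1})$. Since $\tilde g$ vanishes outside $\Disc(0,\Lambda^{J+2})$, the formula for the capacity of an annulus gives
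\[\int_{\mathbb C}|\nabla\tilde g|^2\ge\frac{\pi/2}{\log(\Delta^{C_1}\Lambda^{J+2})}.\]
In all cases $\En(g)\ge\Delta^{-C}\log^{-3}R$, and we conclude by the Dirichlet principle.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:quarter}}

The weight sequence has type $5/2$, so the upper bounds follow from Theorem~\ref{thm:upper}. By Lemma~\ref{lem:heavy}, Proposition~\ref{prop:resistance} applies with $\Delta=R^\delta$ for any $\delta>0$, and with $\Delta=C\log R$ under an exponential moment. Let $\tau_R$ be the exit time of $B_R$. The standard bound on the Green function (see~\cite[Chapter~2]{LP}) gives
\[\E[\tau_R\mid\Map]\le\Reff(\rho\leftrightarrow B_R^c)\sum_{v\in B_R}\deg(v).\]
By Proposition~\ref{prop:round}(ii) and Markov's inequality, $\tau_R\le R^4\Delta^{C}\log^4R$ with high probability. Since $\Disp_n>R$ as soon as $\tau_R\le n$, the lower bounds follow.\qed

\begin{proof}[Proof of Remark~\ref{rem:spectral}]
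The probability $p_{2n}=\Pw_\rho(X_{2n}=\rho)$ is non-increasing in $n$, and the walk stays in $B_{2n}$ up to time $2n$. Hence $np_{2n}\le\deg(\rho)\,\Reff(\rho\leftrightarrow B_{2n}^c)$. In the other direction, reversibility and the Cauchy--Schwarz inequality give $p_{2n}\ge\Pw_\rho(X_n\in B_R)^2/\sum_{v\in B_R}\deg(v)$. For $R=n^{1/4}\log n$, the numerator tends to $1$ in probability by Theorem~\ref{thm:upper}. Proposition~\ref{prop:resistance}, Proposition~\ref{prop:round}(ii) and Lemma~\ref{lem:heavy} give the bounds on $p_{2n}$. The resistance is at most $R^{o(1)}$ by Proposition~\ref{prop:resistance}, and at least $1/\deg(\rho)$.
\end{proof}

\section{Subdiffusivity via beads in the dense phase}\label{sec:dense}

Throughout this section $a\in(\frac32,2)$.

\subsection{Beads of the half-plane map}

We first work in the half-plane Boltzmann map $\Half$, which has an infinite boundary face, see~\cite{Cur}. Its peeling transitions are those of Section~\ref{sec:peeling} with the ratios of $h$ replaced by $1$. After each step, the unexplored part is a copy of $\Half$ independent of the explored part. The law of $\Half$ is invariant under translation along the boundary.

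Fix a corner of the boundary, at a vertex $v_0$. Number the \emph{left sides} and the \emph{right sides} of the boundary $1,2,\dots$, moving away from this corner. A \emph{contact} is an edge whose two sides are a left side $i$ and a right side $j$. For $i+j$ even, such an edge exists with probability $\frac12\nu(-(i+j)/2)$. Contacts are bridges which separate $v_0$ from infinity, so they are linearly ordered. Let $(i_m,j_m)$ be the indices of the $m$-th one, and let $v_m$ be its end on the infinite side. Put $i_0=j_0=0$.

The $m$-th \emph{bead} is the part of the map between $v_{m-1}$ and $v_m$: it consists of the $m$-th contact and of the finite component between this contact and the previous one. Let $\xi_m\ge1$ be the effective resistance between $v_{m-1}$ and $v_m$, and put $S_m=\xi_1+\dots+\xi_m$. By planar duality, $\xi_m$ is also the effective \emph{conductance} between the left and the right boundaries in the dual network of the bead.

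The \emph{bead exploration} always peels the first remaining right side. By planarity, it reveals the beads one after the other, and each bead is complete at the step when its contact is peeled. So the beads form a renewal sequence. By~\eqref{eq:tails}, for $K\ge1$,
\begin{equation}\label{eq:renewal}
cK^{2-a}\le U(K):=\sum_{m\ge0}\P(i_m+j_m\le K)\le\sum_{m\ge0}\P(i_m\le K)\le CK^{2-a}.
\end{equation}
As $U$ is unbounded, the renewal sequence does not terminate, and the beads are i.i.d.

\begin{lem}\label{lem:skip}
For every $\varepsilon>0$ there exists $A\ge1$ with the following property. Let $K\ge1$, $0\le\ell\le K$ and $1\le m\le2K^{2-a}$, and let $N$ be the first index such that $i_N>\ell$. Then $\xi_{N+1}+\dots+\xi_{N+m}$ has the law of $S_m$, and
\[\P(i_{N+m}+j_{N+m}\le AK)\ge1-\varepsilon.\]
\end{lem}

\begin{proof}
The first claim holds because $N$ is a stopping time. Let $\lambda=i_1+j_1$. Wald's identity, applied at the first index $n$ with $i_n+j_n>x$, gives $U(x)\,\E[\lambda\wedge x]\le2x$. Also $\E[N]\le CK^{2-a}$ by~\eqref{eq:renewal}. By Markov's inequality for the truncated increments and Wald's identity again,
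\[\P(i_{N+m}+j_{N+m}>AK)\le\frac{\E[N+m]\;\E[\lambda\wedge AK]}{AK}\le\frac{CK^{2-a}}{U(AK)}\le CA^{a-2}.\qedhere\]
\end{proof}

The next lemma expresses that a large bead contains two long chains of beads.

\begin{lem}\label{lem:recursion}
There exists $c>0$ such that, for all $m\ge1$ and $x>0$,
\[\P(S_m<x)\le1/4\qquad\Longrightarrow\qquad\P(\xi_1\ge x/2)\ge c/m.\]
\end{lem}

\begin{proof}
Let $K=m^{1/(2-a)}$ and let $A$ be given by Lemma~\ref{lem:skip} for $\varepsilon=1/4$. The \emph{size} of a step of the bead exploration is $2j$ if it discovers a face of degree $2j$, and $2j+2$ if it swallows a component carrying $2j$ sides. The sizes are i.i.d., with a tail of order $y^{1-a}$ at level $y$. Let $\Sigma_t$ be the sum of the first $t$ sizes. Truncating at $K$, we get $\P(\Sigma_t>K)\le CtK^{1-a}$, and so $\sum_{t\ge0}\P(\Sigma_t\le K)\ge cK^{a-1}$.

Call a bead \emph{special} if its exploration discovers a face of degree at least $3AK$ at a moment when the previous steps in this bead have total size at most $K$. For $t\geq0$, consider the event that $\Sigma_t\le K$ and that step $t+1$ discovers a face of degree at least $3AK$. These events are disjoint, and by~\eqref{eq:tails} their total probability is at least a constant $c>0$. On each of them, a special bead starts at some $v_n$ with $i_n+j_n\le K$. Hence $c\le U(K)\,\P(\text{the first bead is special})$. By~\eqref{eq:renewal}, the first bead is special with probability at least $c/m$.

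Condition on this event, and stop just after the large face $F$ is discovered. The unexplored part is a copy of $\Half$. From left to right, its boundary consists of original left sides, then $\ell\le K$ sides of faces discovered earlier, then at least $3AK-1$ sides of $F$, then original right sides.

Run a new bead exploration from the corner at the left end of the sides of $F$, and apply Lemma~\ref{lem:skip}. With probability at least $1/2$, it uses at most $AK$ sides and finds $m$ consecutive beads of total resistance at least $x$, lying between the original left boundary and $F$. Next, run a bead exploration from the corner between $F$ and the original right boundary, with $\ell=0$. With conditional probability at least $1/2$, it finds in the same way $m$ consecutive beads of total resistance at least $x$, lying between $F$ and the original right boundary.

Each of these $2m$ beads is connected, contains an edge of $F$, and contains no contact of the original map. So they all lie in the first original bead. The dual network of that bead thus contains two edge-disjoint subnetworks, each of conductance at least $x$. One joins the left boundary to $F$, and the other joins $F$ to the right boundary. Rayleigh monotonicity and the series law give $\xi_1\ge x/2$.
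\end{proof}

\begin{prop}\label{prop:superlinear}
There exists $\delta>0$ such that $\P(S_m\ge m^{1+\delta})\to1$ as $m\to\infty$.
\end{prop}

\begin{proof}
For $x\ge1$ let $G(x)=\E[\xi_1\wedge x]\in[1,x]$. The sum $\sum_{i\le m}\xi_i\wedge x$ has mean $mG(x)$ and variance at most $mxG(x)$. By Chebyshev's inequality,
\begin{equation}\label{eq:cheb}
\P(S_m<x)\le\frac{\kappa}{(\kappa-1)^2}\qquad\text{whenever }\kappa:=\frac{mG(x)}{x}>1.
\end{equation}
For $m=\lceil6x/G(x)\rceil$ this bound is less than $1/4$. Lemma~\ref{lem:recursion} then gives $\P(\xi_1\ge x/2)\ge cG(x)/x$. Taking $x=4y$ with $y\ge1$, we obtain
\[G(2y)-G(y)\ge y\,\P(\xi_1\ge2y)\ge\tfrac c4\,G(y).\]
Hence $G(x)\ge cx^\delta$ for some $\delta>0$. For $x=m^{1+\delta}$ we get $\kappa\ge cm^{\delta^2}$, and~\eqref{eq:cheb} concludes the proof.
\end{proof}

\subsection{Resistance of annuli in \texorpdfstring{$\Map$}{the map}}

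\begin{prop}\label{prop:annulus}
Let $\gamma=(4-2a)(1+\delta)$, with $\delta$ as above. With high probability there is a function $g$ on the vertices of $\Map$ such that $g=1$ on $B_R$, $g=0$ outside $B_{R\log^4R}$, and $\En(g)\le R^{-\gamma}$.
\end{prop}

\begin{proof}
Fix $\varepsilon\in(0,1/2)$ and let $A$ be given by Lemma~\ref{lem:skip}. Put $k=\lceil R^{2a-2}\log R\rceil$ and $k'=\lceil k\log R\rceil$. Start with any peeling algorithm and let $K_i=\max(2P_i,R^2)$. Let $T$ be the first $i\ge k$ such that step $i+1$ discovers a face of degree at least $AK_i/\varepsilon$, and call this face $F$.

We first check that $T<k'$ with high probability. Since $h$ is increasing, \eqref{eq:tails} shows that step $i+1$ discovers such a face with conditional probability at least $cK_i^{1-a}$. It therefore suffices to show that $\sum_{k\le i<k'}K_i^{1-a}\to\infty$ in probability. By Proposition~\ref{prop:round}(i), for every $\eta>0$ there exists $L$ such that $\P(K_i^{a-1}>Li)\le\eta$ for all $i\ge k$, once $R$ is large. By Markov's inequality, with probability at least $1-2\eta$, the indices $i$ with $K_i^{a-1}\le Li$ carry at least half of the sum $\sum_{k\le i<k'}1/i$. As this sum tends to infinity, the claim follows.

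Write $K=K_T$, $p=P_{T+1}$ and $m=\lceil K^{2-a}\rceil\ge R^{4-2a}$. After step $T+1$, the contour consists of $\ell=2P_T-1\le K$ \emph{old} sides and of $\deg(F)-1$ sides of $F$. Also $2p\ge\deg(F)\ge AK/\varepsilon$. We now switch to the bead exploration, from the corner at which the left sides begin with the old ones and the right sides begin with those of $F$. In the notation of Lemma~\ref{lem:skip}, call it \emph{successful} if
\[i_{N+m}+j_{N+m}\le AK\qquad\text{and}\qquad\xi_{N+1}+\dots+\xi_{N+m}\ge m^{1+\delta}.\]
In $\Half$, success has probability at least $1-2\varepsilon$ for large $R$, by Lemma~\ref{lem:skip} and Proposition~\ref{prop:superlinear}. A successful run uses at most $2\varepsilon p$ of the $2p$ initial sides. So it can also be performed in $\Map$, where it ends with a half-perimeter $p'\ge(1-\varepsilon)p$. Its probability there is its probability in $\Half$ multiplied by $h(p')/h(p)$, which is at least $1-\varepsilon$ by~\eqref{eq:h}. Success therefore has probability at least $1-3\varepsilon$ in $\Map$.

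In case of success, the contacts number $N$ and $N+m$ have the face $F$ on both sides, so they are bridges of $\Map$. The closure of $\Omega_T$ is connected, contains neither of them, and contains the old sides. Hence it lies on the finite side of contact number $N$. Let $g$ be equal to $1$ on this finite side and at $v_N$, equal to $0$ at $v_{N+m}$ and beyond, and harmonic in between. Its energy is the inverse of $\xi_{N+1}+\dots+\xi_{N+m}$, so it is at most $R^{-\gamma}$.

By Proposition~\ref{prop:round}(iii), with high probability $B_R\subset\ee_k$ and $\ee_{k'}\subset B_{R\log^3R}$. The first inclusion gives $g=1$ on $B_R$. The support of $g$ is separated from infinity by an edge of $F$, and $F$ belongs to $\ee_{k'}$. By Proposition~\ref{prop:round}(ii), this support lies in $B_{R\log^4R}$ with high probability. Since $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
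Put $R'=2R\log^4(2R)$ and $n=\lfloor R^{2a-1+\gamma}/\log R\rfloor$. Call a vertex $v$ \emph{good} if some function of energy at most $R^{-\gamma}$ is equal to $1$ on $B_{2R}(v)$ and vanishes outside $B_{R'}(v)$. By Proposition~\ref{prop:annulus}, $\rho$ is good with high probability. Define
\[\psi(v)=\mathbf 1_{v\text{ is good}}\;\Pw_v\Big(\max_{k\le n}\dgr(v,X_k)>2R'\Big).\]
Suppose that $B_R$ contains a good vertex, and let $g$ be the corresponding function. Then $g=1$ on $B_R$, and $g$ vanishes at every vertex at distance more than $2R'$ from some point of $B_R$. Lemma~\ref{lem:energy} therefore gives $\sum_{v\in B_R}\psi(v)\le8nR^{-\gamma}$. This bound is trivial if $B_R$ contains no good vertex. By~\eqref{eq:mtp},
\[\tE\big[\psi(\rho)\,|B_R|\big]=\tE\sum_{v\in B_R}\psi(v)\le\frac{8R^{2a-1}}{\log R}.\]
Since $|B_R|\approx R^{2a-1}$, it follows that $\psi(\rho)\to0$ in probability. Thus $\Disp_n\le2R'$ with high probability. Finally $2a-1+\gamma=3+(4-2a)\delta$, so the theorem holds for every $s$ such that $1/(3+(4-2a)\delta)<s<1/3$.
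\end{proof}

\end{document}
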